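\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\lra{\longrightarrow}

\title[Spaces of rectangular matrices of constant rank]
{The maximal dimension of spaces \\ of rectangular matrices of constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to one unit, the maximal dimension of a linear space of complex $a\times b$ matrices of constant rank $r$, for every $r$, as soon as $b-a\ge 7\sqrt b$. It is $b-r+1$ or $b-r+2$, and both values occur. For all shapes, square ones included, we determine it up to a bounded error when $r\le(1-\varepsilon)b$. The proofs rest on a rigidity property of the associated vector bundle on $\PP^n$: its class in the Grothendieck group is a combination of line bundles of degree $O(1+r/n)$.
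\end{abstract}

\maketitle

\section{Introduction}

How large can a linear space of complex $a\times b$ matrices be, if all its nonzero elements have the same rank $r$? We assume $1\le r\le a\le b$ and denote the maximal dimension by $l(r;a,b)$. The determination of this number is an old problem of linear algebra. Building on work of Sylvester \cite{Syl}, Westwick \cite{W87} proved that
\begin{equation}\label{westwick}
b-r+1\;\le\; l(r;a,b)\;\le\; a+b-2r+1 .
\end{equation}

The problem is closely tied to vector bundles on projective space \cite{Syl,EH}. A space of constant rank $r$ and dimension $n+1$ defines an exact sequence
\begin{equation}\label{basic}
0\lra \cK\lra \cO_{\PP^n}^{\oplus a}\stackrel{\psi}{\lra}\cO_{\PP^n}(1)^{\oplus b}\lra\cC\lra 0,
\end{equation}
where $\cK$ and $\cC$ are vector bundles of ranks $a-r$ and $b-r$. The image $\cE$ of $\psi$ has rank $r$, and both $\cE$ and $\cE^\vee(1)$ are globally generated. In particular $\cE$ is uniform.

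\medskip\noindent{\it Examples}. Let $P_j$ denote the space of polynomials of degree at most $j$ in one variable.
\begin{enumerate}
\item Multiplication embeds $P_{b-r}$ in $\operatorname{Hom}(P_{r-1},P_{b-1})$ as a space of constant rank $r$. Padding with zeros gives the lower bound in \eqref{westwick}.
\item For $n\ge2$ and $d\ge1$, let $f\in P_n$ act by
$$P_{dn}\lra P_{dn+n-2},\qquad g\mapsto fg'-d\,f'g .$$
If $f\ne0$ the kernel is spanned by $f^d$, so the rank is constant, equal to $dn$. After padding, we see that $l(r;a,b)\ge b-r+2$ whenever $r<a$ and $b-r+1$ divides $r$. Spaces with these invariants were found by Westwick \cite{W90}; for the $SL_2$-equivariant description see \cite{BFL}.
\end{enumerate}

\smallskip
Many other spaces have been constructed, from instanton bundles \cite{BFM}, from representations of the classical groups \cite{LM}, and from Steiner and syzygy bundles \cite{MM}. Much less is known about upper bounds. Westwick showed that the lower bound in \eqref{westwick} is exact if $b-r+1$ does not divide $(a-1)!/(r-1)!$. One also has $l(r;a,b)\le\max(r+1,b-r+1)$, because uniform bundles of rank less than $n$ split; compare \cite{Bea}. Ellia and Menegatti \cite{EM} refined this for square matrices, using the classification of uniform bundles of rank at most $n+1$. The splitting theorem of Du, Gao and Zhang \cite{DGZ} reaches further, but it can only apply to $\cE$ when $r<2n$. Apart from such cases and some results in small corank, \eqref{westwick} has to our knowledge remained the best estimate, although the analogous problem for symmetric matrices was solved by Ilic and Landsberg \cite{IL}.

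The two sides of \eqref{westwick} differ by $a-r$. Our main result reduces this difference to one, unless the matrices are nearly square.

\begin{theorem}\label{main}
Suppose that
\begin{equation}\label{hyp}
(b-a)(b-r)\ge 44\,b .
\end{equation}
Then $l(r;a,b)$ is equal to $b-r+1$ or to $b-r+2$. In particular this holds for every $r$ when $b-a\ge7\sqrt b$.
\end{theorem}

There are about $X^3/6$ triples $r\le a\le b\le X$, and \eqref{hyp} fails for only $O(X^2\log X)$ of them. In many cases we can decide between the two values.

\begin{theorem}\label{exact}
Assume \eqref{hyp}, and set $n=b-r+1$ and $d=\lfloor r/n\rfloor$.
\begin{enumerate}
\item If $r<a$ and $n$ divides $r$, then $l(r;a,b)=b-r+2$.
\item If $l(r;a,b)=b-r+2$, there are integers $0\le d_1,\ldots,d_{a-r}\le d$ such that the coefficient of $t^n$ in
$$(1-t)^{-a}\prod_{i=1}^{a-r}\big(1-(d_i+1)t\big)$$
is zero.
\item If $r\ge d(a+b-2r)+2\sqrt{d(d+1)(a-r)(b-r)}$, then
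$$l(r;a,b)=b-r+1.$$
\end{enumerate}
\end{theorem}

For instance $l(6000;8000,8999)=3001$, where \eqref{westwick} gives the upper bound $5000$. Without any assumption on the shape, we prove the following.

\begin{theorem}\label{square}
If $r<b$, then
$$l(r;a,b)\le\max\Big(b-r+2,\;\; a-r+1+\frac{44\,b}{b-r}\Big).$$
In particular, if $r\le(1-\varepsilon)b$, the lower bound in \eqref{westwick} is exact up to an error of at most $44/\varepsilon$.
\end{theorem}

In a space of dimension greater than $b-r+2$, both $\cK$ and $\cC$ would have rank at most $n-2$. Such bundles are notoriously hard to construct or to exclude, and we do not attempt to classify them. We work instead with $\cE$, whose rank is large but whose Chern classes turn out to be very constrained. The key statement covers matrices of forms of any degree $m\ge1$.

\begin{theorem}\label{rigid}
Let $\cE$ be a vector bundle of rank $r$ on $\PP^n$, such that $\cE$ and $\cE^\vee(m)$ are globally generated. Then in the Grothendieck group of $\PP^n$,
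$$[\cE]=\sum_{|i|<22m(1+r/n)}N_i\,[\cO(i)]$$
for some integers $N_i$.
\end{theorem}

For $m=1$ this is a genuine restriction as long as $r$ is at most a small multiple of $n^2$, far beyond the ranks in which uniform bundles have been classified. Its proof compares a lower bound coming from integrality with an upper bound coming from positivity. The comparison is modelled on P\'olya's theorem on integer valued entire functions \cite{Pol}. De Concini and Reichstein \cite[\S3]{DR} used the integrality conditions of Schwarzenberger in a similar spirit, for bundles of small rank with Chern roots on the unit circle.

We do not obtain the bound $b-r+2$ when \eqref{hyp} fails, and we do not decide between $b-r+1$ and $b-r+2$ in all cases. These two problems are discussed in \S\ref{remaining}.

\medskip\noindent{\it Overview:} Section 2 collects the few facts we need on Chern classes. In section 3 we bound the power sums of the Chern roots of $\cE$ and prove Theorem \ref{rigid}. In section 4 we deduce that $\cK$ has the Chern classes of a sum of line bundles, and then that $\cC$ has rank at least $n-1$; this gives Theorems \ref{main} and \ref{square}. Section 5 deals with spaces of dimension $b-r+2$ and contains the proof of Theorem \ref{exact}.

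\section{Preliminaries}

\subsection{Notation}
The base field is $\CC$, and $n\ge1$. We write $\cO$ for $\cO_{\PP^n}$, and we regard Chern classes and components of the Chern character as numbers, by means of the powers of the hyperplane class. The Chern polynomial of a vector bundle $\cF$ is $c_t(\cF)=\sum_{j\le n}c_j(\cF)t^j$. We write $(s)_j=s(s+1)\cdots(s+j-1)$, so that $(1-t)^{-s}=\sum_j (s)_jt^j/j!$.

\subsection{Chern roots}\label{roots}
If $\cF$ has rank $k$, its {\it Chern roots} are the complex numbers $x_1,\ldots,x_k$ defined by $c_t(\cF)=\prod_i(1+x_it)$. We allow $k>n$. In all cases $c_j(\cF)$ is the $j$-th elementary symmetric function of the $x_i$ for $j\le n$. Hence the usual formulas for duals, twists and the Chern character hold in degrees at most $n$.

The Grothendieck group $K(\PP^n)$ is free over $\ZZ$, and the classes of any $n+1$ consecutive line bundles form a basis. We pair it with the polynomials of degree at most $n$, by setting $\langle\xi,x^j\rangle=j!\,\mathrm{ch}_j(\xi)$ and extending linearly. The pairing is additive in $\xi$, and
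\begin{equation}\label{pairing}
\langle[\cF],\phi\rangle=\sum_{i=1}^k\phi(x_i),\qquad \langle[\cO(i)],\phi\rangle=\phi(i)\qquad(\deg\phi\le n).
\end{equation}

\subsection{Positivity}\label{pos}
If $\cF$ is globally generated, its Chern classes are nonnegative \cite[Example 12.1.7]{Ful}. This applies also to the dual of the kernel of a surjection $\cO^{\oplus N}\to\cF$. Therefore the series
$$c_t(\cF^\vee)^{-1}=\prod_i(1-x_it)^{-1}$$
has nonnegative coefficients in degrees at most $n$. We use no other positivity.

\section{The image bundle}

In this section $\cE$ is a vector bundle of rank $r\ge1$ on $\PP^n$, such that $\cE$ and $\cE^\vee(m)$ are globally generated. Its Chern roots are $x_1,\ldots,x_r$, and we set
$$p_j=\sum_{i=1}^rx_i^j,\qquad R=1+\frac rn,\qquad T=7mR .$$

\subsection{Power sums}
The standard estimate for the Chern classes of a globally generated bundle is $c_j\le c_1^j$; see \cite[Proposition 2.5]{IL} for its use in our context. Here $c_1(\cE)$ can be of order $mr$. Using $\cE$ and $\cE^\vee(m)$ together, we gain a factor of order $n$ in the rate of growth.

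\begin{prop}\label{moments}
For $1\le j\le n$ we have $|p_j|\le\frac27\,n^2\,T^j$.
\end{prop}

\begin{proof}
Consider the two power series
$$s(u)=\prod_{i=1}^r\Big(1-\frac{x_iu}{m}\Big)^{-1},\qquad
g(u)=\prod_{i=1}^r\Big(1+\frac{m-x_i}{m}\cdot\frac u{1-u}\Big).$$
The $i$-th factor of $g$ equals $(1-x_iu/m)/(1-u)$, so that
\begin{equation}\label{factor}
s(u)g(u)=(1-u)^{-r}.
\end{equation}
Let $S$ and $G$ be the polynomials obtained from $s$ and $g$ by keeping the terms of degree at most $n$. By \S\ref{pos}, $S$ has nonnegative coefficients. So does $G$, because
$$g(u)\equiv\sum_{j=0}^n\frac{c_j(\cE^\vee(m))}{m^j}\Big(\frac u{1-u}\Big)^j\pmod{u^{n+1}}.$$
Since $S(0)=G(0)=1$, it follows from \eqref{factor} that each coefficient of $S$ and of $G$ is at most the corresponding coefficient of $(1-u)^{-r}$.

Set $\rho=1/(7R)$ and $\sigma=1/(2R)$. The inequality $-\log(1-z)\le z/(1-z)$, valid for $0\le z<1$, gives
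\begin{align*}
(1-\sigma)^{-2r}&\le\exp\Big(\frac{2rn}{n+2r}\Big)\le e^n,\\
(1-\rho)^{-r}&\le\exp\Big(\frac{rn}{6n+7r}\Big)\le e^{n/7}.
\end{align*}

We claim that $S$ has no zero in the disc $|u|\le\rho$. The series $SG-(1-u)^{-r}$ has no term of degree at most $n$. Its coefficients are bounded in absolute value by those of $(1-u)^{-2r}$, since it is the difference of two series whose coefficients are nonnegative and satisfy this bound. So for $|u|\le\rho$,
$$\big|S(u)G(u)-(1-u)^{-r}\big|\le\Big(\frac\rho\sigma\Big)^n(1-\sigma)^{-2r}\le\Big(\frac{2e}7\Big)^n.$$
On the other hand $|1-u|^{-r}\ge e^{-r\rho}\ge e^{-n/7}$. As $e^{8/7}<7/2$, the claim follows.

Hence $h=\log S=\sum_{j\ge1}h_ju^j$ is holomorphic in a neighbourhood of this disc. On the disc $|S|\le(1-\rho)^{-r}$, so $\operatorname{Re}h\le n/7$. We conclude with Carath\'eodory's argument. For $j\ge1$,
$$h_j\rho^j=-\frac1\pi\int_0^{2\pi}\Big(\frac n7-\operatorname{Re}h(\rho e^{i\theta})\Big)e^{-ij\theta}\,d\theta .$$
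The function in parentheses is nonnegative, with mean value $n/7$. Thus $|h_j|\rho^j\le2n/7$. Finally, for $j\le n$ the number $h_j$ is also the $j$-th coefficient of $\log s$, which is $p_j/(jm^j)$.
\end{proof}

\subsection{Integrality}
We now bring in the lattice $K(\PP^n)$.

\begin{proof}[Proof of Theorem \ref{rigid}]
Write
$$[\cE]=\sum_{i=-\lfloor n/2\rfloor}^{\lceil n/2\rceil}N_i\,[\cO(i)],\qquad N_i\in\ZZ,$$
and put $N_i=0$ for the other indices. Let $w$ be the largest value of $|i|$ for which $N_i\ne0$. Suppose, for a contradiction, that $w\ge22mR$. Since $n\ge2w-1\ge42mR$, we then have
\begin{equation}\label{sizes}
w\ge2T,\qquad n\ge6T,\qquad n\ge42 .
\end{equation}

For $0\le L\le n-2w+1$, the polynomial
$$\phi_L(x)=x^{L+1}\prod_{j=1}^{w-1}(x^2-j^2)$$
has degree at most $n$ and vanishes at all integers $i$ with $|i|<w$. By \eqref{pairing},
$$\langle[\cE],\phi_L\rangle=w^L\,(2w-1)!\,\big(N_w-(-1)^LN_{-w}\big).$$
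We can choose $L\ge n-2w$ so that the last factor is nonzero. Indeed, if $2w\le n$, one of the two values $L=n-2w$ and $L=n-2w+1$ will do. If $2w=n+1$, then $N_{-w}=0$ and we take $L=0$. This factor being an integer, we obtain
$$\big|\langle[\cE],\phi_L\rangle\big|\ge w^L(2w-1)! .$$

Since $\phi_L$ has no constant term, Proposition \ref{moments} and the product formula for $\sinh$ give the upper bound
\begin{align*}
\big|\langle[\cE],\phi_L\rangle\big|&\le\frac27\,n^2\,T^{L+1}\prod_{j=1}^{w-1}(T^2+j^2)\\
&\le\frac27\,n^2\,T^L\,(w-1)!^2\;\frac{\sinh\pi T}{\pi}
\;\le\;\frac{n^2}{21}\,T^L\,(w-1)!^2\,e^{\pi T}.
\end{align*}
Now
$$\frac{(2w-1)!}{(w-1)!^2}=(2w-1)\binom{2w-2}{w-1}\ge2^{2w-2}.$$
Comparing the two bounds and using \eqref{sizes}, we find
$$2^{n-2}\le2^{L+2w-2}\le\frac{n^2}{21}\,e^{\pi n/6}.$$
As $\log2-\pi/6>1/6$, this implies $e^{n/6}<n^2/5$. But the latter inequality is false for $n=42$, and $e^{n/6}/n^2$ is increasing for $n\ge12$. This contradicts \eqref{sizes}.
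\end{proof}

\begin{example}
In the second example of the introduction, $\cK=\cO(-d)$ and $[\cE]=(r+1)[\cO]-[\cO(-d)]$, with $d=r/n$. For $d\le n/2$ this is the unique expansion of $[\cE]$ in the basis used above. So for $m=1$, Theorem \ref{rigid} is optimal up to the value of the constant.
\end{example}

\section{Kernel and cokernel}

In this section $\psi:\cO^{\oplus a}\to\cO(m)^{\oplus b}$ is a morphism of constant rank $r\ge1$ on $\PP^n$, with kernel $\cK$, image $\cE$ and cokernel $\cC$. We set $k=a-r$. The four bundles $\cK^\vee$, $\cE$, $\cE^\vee(m)$ and $\cC(-m)$ are quotients of trivial bundles, hence globally generated.

\subsection{The kernel}
Theorem \ref{rigid} becomes much more precise for a bundle whose rank is somewhat smaller than $n$.

\begin{prop}\label{kernel}
Suppose that $n-k\ge44m(1+r/n)$. Then there are integers $d_1,\ldots,d_k\ge0$ such that
$$c_t(\cK)=\prod_{i=1}^k(1-d_it).$$
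Consequently,
\begin{equation}\label{cokernel}
c_t(\cC(-m))\equiv(1-mt)^{-a}\prod_{i=1}^k\big(1-(d_i+m)t\big)\pmod{t^{n+1}}.
\end{equation}
\end{prop}

\begin{proof}
By Theorem \ref{rigid}, the class $[\cK]=a[\cO]-[\cE]$ is a combination of the classes $[\cO(i)]$ with $|i|\le w$, for some integer $0\le w<22m(1+r/n)$. Suppose that a Chern root $y$ of $\cK$ does not belong to $\{-w,\ldots,w\}$. Let $\phi$ be the monic polynomial with simple zeros at these $2w+1$ integers and at the Chern roots of $\cK$ different from $y$, and no other zeros. Its degree is at most $2w+k\le n$, so we can compute $\langle[\cK],\phi\rangle$ from \eqref{pairing} in two ways. The expansion in line bundles gives zero. The Chern roots give a positive multiple of $\phi(y)\ne0$, a contradiction.

So the Chern roots of $\cK$ are integers $-d_1,\ldots,-d_k$. The polynomial $c_t(\cK^\vee)=\prod_i(1+d_it)$ has nonnegative coefficients, hence no positive zero, and therefore $d_i\ge0$. Finally, \eqref{cokernel} is the Whitney formula for the exact sequence
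\[
0\lra\cK(-m)\lra\cO(-m)^{\oplus a}\lra\cO^{\oplus b}\lra\cC(-m)\lra0.\qedhere
\]
\end{proof}

\subsection{The cokernel}
The rank of $\cC$ is controlled by the vanishing of the coefficients in \eqref{cokernel}. When the $d_i$ are all equal, these coefficients are values of a Meixner polynomial up to a positive factor, and the next lemma reflects the classical fact that its zeros are more than one unit apart. The proof is an interlacing argument of a standard kind; see \cite{BKS} for difference operators that preserve the spacing of zeros.

\begin{lemma}\label{mesh}
Let $r\ge1$, and let $\delta_1,\ldots,\delta_k\ge1$ be real numbers. Then no two consecutive coefficients of the series
$$(1-t)^{-r-k}\prod_{i=1}^k(1-\delta_it)$$
are both zero.
\end{lemma}

\begin{proof}
After cancelling the factors with $\delta_i=1$, we may assume that $\delta_i>1$ for all $i$. We prove by induction on $\ell=0,\ldots,k$ that
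$$(1-t)^{-r-k}\prod_{i=1}^\ell(1-\delta_it)=\sum_{j\ge0}\frac{(r+k-\ell)_j}{j!}\,q_\ell(j)\,t^j,$$
where $q_\ell$ is a real polynomial of degree $\ell$, with $q_\ell(0)=1$, having $\ell$ positive zeros at mutual distances strictly greater than one. The lemma follows from the case $\ell=k$.

We start with $q_0=1$. Let $\ell<k$, and write $q=q_\ell$, $\delta=\delta_{\ell+1}$ and $s=r+k-\ell\ge2$. Multiplying the series by $1-\delta t$, we obtain the required formula with
$$q_{\ell+1}(x)=\frac{(x+s-1)\,q(x)-\delta x\,q(x-1)}{s-1}.$$
In particular $q_{\ell+1}(0)=1$. The leading coefficient of $q$ has sign $(-1)^\ell$. Since $\delta>1$, the polynomial $q_{\ell+1}$ has degree $\ell+1$, and sign $(-1)^{\ell+1}$ near $+\infty$. This settles the case $\ell=0$.

Otherwise, let $z_1<\cdots<z_\ell$ be the zeros of $q$. Because of their spacing, $q(z_i-1)$ has sign $(-1)^{i-1}$ and $q(z_i+1)$ has sign $(-1)^i$. Hence
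$$q_{\ell+1}(z_i)=-\frac{\delta z_i}{s-1}\,q(z_i-1)\quad\text{and}\quad q_{\ell+1}(z_i+1)=\frac{z_i+s}{s-1}\,q(z_i+1)$$
both have sign $(-1)^i$. So $q_{\ell+1}$ has a zero in each of the $\ell+1$ open intervals
$$(0,z_1),\quad(z_1+1,z_2),\quad\ldots,\quad(z_{\ell-1}+1,z_\ell),\quad(z_\ell+1,+\infty).$$
These zeros are more than one unit apart, which completes the induction.
\end{proof}

\begin{prop}\label{dichotomy}
Either $n\le b-r+1$, or $n<a-r+44m(1+r/n)$.
\end{prop}

\begin{proof}
If the second inequality fails, Proposition \ref{kernel} applies. Replace $t$ by $t/m$ in \eqref{cokernel} and use Lemma \ref{mesh} with $\delta_i=1+d_i/m$. We find that $c_{n-1}(\cC(-m))$ and $c_n(\cC(-m))$ are not both zero. So the rank $b-r$ of $\cC$ is at least $n-1$.
\end{proof}

\subsection{Upper bounds}
We return to matrices of linear forms.

\begin{proof}[Proof of Theorems \ref{main} and \ref{square}]
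In both statements $r<b$. Let $n+1=l(r;a,b)$, and suppose that $n\ge b-r+2$. Then $1+r/n\le b/(b-r)$, and Proposition \ref{dichotomy}, applied to \eqref{basic}, gives
$$n<a-r+\frac{44\,b}{b-r}.$$
This proves Theorem \ref{square}. Under \eqref{hyp} the right hand side is at most $b-r$, which contradicts our assumption on $n$. So $l(r;a,b)\le b-r+2$. Finally, if $b-a\ge7\sqrt b$, then $(b-a)(b-r)\ge(b-a)^2\ge49\,b$ for all $r\le a$.
\end{proof}

\begin{remark}
The same argument shows that an $a\times b$ matrix of forms of degree $m$ cannot have constant rank $r$ on $\PP^{b-r+2}$ if $(b-a)(b-r)\ge44\,mb$. Moreover, the facts recalled in section 2 hold in the Chow ring of projective space over any algebraically closed field. So all the upper bounds in this paper are valid in arbitrary characteristic.
\end{remark}

\section{Spaces of dimension $b-r+2$}

We now prove Theorem \ref{exact}. Throughout \S\ref{necessary} and \S\ref{nosolution} we assume \eqref{hyp}, and set
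$$k=a-r,\qquad c=b-r,\qquad n=c+1,\qquad d=\lfloor r/n\rfloor .$$
Part (1) follows from Theorem \ref{main} and the second example of the introduction. For the other parts we use the following observation: if $\delta\ge\delta'\ge0$, the series
\begin{equation}\label{ratio}
\frac{1-\delta't}{1-\delta t}=1+\frac{(\delta-\delta')\,t}{1-\delta t}
\end{equation}
has nonnegative coefficients and constant term one.

\subsection{A necessary condition}\label{necessary}
Suppose that there is a space of constant rank $r$ and dimension $b-r+2=n+1$. By \eqref{hyp},
$$n-k>b-a\ge\frac{44\,b}{b-r}\ge44\Big(1+\frac rn\Big),$$
so Proposition \ref{kernel} applies. It provides integers $d_i\ge0$ such that $c_t(\cC(-1))$ agrees up to degree $n$ with
\begin{equation}\label{series}
F(t)=(1-t)^{-a}\prod_{i=1}^k\big(1-(d_i+1)t\big).
\end{equation}
The next statement is part (2) of Theorem \ref{exact}.

\begin{prop}\label{extremal}
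The coefficient of $t^n$ in $F$ is zero, and $d_i\le d$ for all $i$.
\end{prop}

\begin{proof}
The first assertion holds because $\cC$ has rank $n-1$. Since $\cC(-1)$ is globally generated, $F$ has nonnegative coefficients up to degree $n$. By \eqref{ratio}, the same is true of
$$F(t)\prod_{j\ne i}\frac{1-t}{1-(d_j+1)t}=\frac{1-(d_i+1)t}{(1-t)^{r+1}}.$$
The coefficient of $t^n$ in this series is $\binom{r+n-1}{n-1}\big(\frac rn-d_i\big)$. Hence $d_i\le r/n$.
\end{proof}

\subsection{A range without solutions}\label{nosolution}
Together with Theorem \ref{main} and Proposition \ref{extremal}, the following statement proves part (3) of Theorem \ref{exact}. It amounts to a bound for the smallest zero of a Meixner polynomial, of the type studied in \cite{IsL}. We give a direct proof.

\begin{prop}\label{positive}
Suppose that
$$r\ge d(k+c)+2\sqrt{d(d+1)kc}.$$
Then for all $0\le d_1,\ldots,d_k\le d$, the coefficient of $t^n$ in \eqref{series} is positive.
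\end{prop}

\begin{proof}
If $d=0$ or $k=0$, then $F=(1-t)^{-r}$ and there is nothing to prove. So let $d,k\ge1$. By \eqref{ratio}, it is enough to show that
$$H(t)=(1-t)^{-a}\big(1-(d+1)t\big)^k=\sum_{j\ge0}\frac{(r)_j}{j!}\,v_j\,t^j$$
has positive coefficients up to degree $n$. This series satisfies
$$(1-t)\big(1-(d+1)t\big)H'(t)=\big(r-kd-(d+1)rt\big)H(t).$$
Hence $v_0=1$ and, with the convention $v_{-1}=0$,
$$(r+j)\,v_{j+1}=\big(r-kd+(d+2)j\big)\,v_j-(d+1)j\,v_{j-1}\qquad(j\ge0).$$
Set
$$z=\sqrt{\frac{dk}{(d+1)c}},\qquad\theta=\frac1{1+z}.$$
We show by induction that $v_{j+1}\ge\theta v_j>0$ for $0\le j\le c$. At step $j$ we know that $v_j>0$ and $v_{j-1}\le v_j/\theta$. The recurrence then gives
\begin{align*}
(r+j)(v_{j+1}-\theta v_j)&\ge(1-\theta)\Big(r-kd\Big(1+\frac1z\Big)-j\big(d+(d+1)z\big)\Big)v_j\\
&\ge(1-\theta)\Big(r-d(k+c)-2\sqrt{d(d+1)kc}\Big)v_j\;\ge\;0.
\end{align*}
Since $n=c+1$, we are done.
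\end{proof}

\begin{example}
For $(r,a,b)=(2950,2980,3949)$ we have $k=30$, $c=999$ and $d=2$. We get $l(2950;2980,3949)=1000$. Westwick's divisibility criterion does not apply here, and \eqref{westwick} gives the upper bound $1030$.
\end{example}

\subsection{The remaining cases}\label{remaining}
The equation in Theorem \ref{exact}(2) has solutions in which $n$ does not divide $r$. For example, when $k=2$ and $d_1=d_2=d$ it reads
$$(r-dn)(r-dn+1)=d(d+1)\,n .$$
So to determine $l(r;a,b)$ in the whole range \eqref{hyp}, one has to answer the following question.

\begin{question}
Which solutions of the equation in Theorem \ref{exact}(2) come from spaces of matrices of constant rank?
\end{question}

For nearly square matrices, Theorem \ref{rigid} still constrains the class of $\cK$ if $r$ is small compared with $n^2$. But the rank of $\cK$ may then be too close to $n$ for the proof of Proposition \ref{kernel}. Negative multiplicities are no longer excluded, and Lemma \ref{mesh} does not apply.

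\begin{question}
Does the inequality $l(r;a,b)\le b-r+2$ hold for all $r\le a\le b$?
\end{question}

\end{document}
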